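\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{Nr}[equation]{}
\numberwithin{equation}{section}

\title[The algebraic K-groups of local fields]{The $p$-adic regulator and the algebraic K-groups of local fields}
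\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a finite extension of $\Q_p$ and $n\geq 2$. We prove that the image of the $p$-adic regulator on $K_{2n-1}(L)$ spans $H^1(L,\Q_p(n))$ and is countable. It follows that all K-groups of $L$ have finite torsion, and that $K_{2n}(L)$ is the direct sum of a finite cyclic group and a $\Q$-vector space. This extends Merkurjev's theorem on $K_2$ to all degrees and answers a question of Weibel.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $L$ be an extension of $\Q_p$ of finite degree $d$. Its K-theory comes in two forms: Quillen's groups $K_i(L)$ of the underlying abstract field, and the completed groups $K_i(L;\Z_\ell)$. In degree two the relation between them is classical. By a theorem of Moore \cite{Moore}, $K_2(L)$ is the direct sum of the group of roots of unity of $L$ and a divisible group. Tate \cite{Tate} conjectured that the divisible summand is torsion free, and Merkurjev \cite{Merkurjev} proved this in 1983.

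In higher degrees the completed groups are known as well. Their ranks were found by Wagoner \cite{Wagoner} and Panin \cite{Panin}, and their precise structure by Hesselholt and Madsen \cite{HM03} and by Rognes and Weibel \cite{RW}. For $i\geq2$ they are finite, except that each $K_{2n-1}(L;\Z_p)$ has a summand $\Z_p^d$. This information does not determine the torsion in Quillen's groups. Each copy of $\Z_p$ may come either from elements of infinite order in $K_{2n-1}(L)$, or from a subgroup $\Q_p/\Z_p$ of $K_{2n-2}(L)$. Weibel \cite[Warning VI.7.5]{Weibel} raised the problem of deciding between the two, and noted that he knew no example of the second kind. In terms of the $p$-adic regulator
\[
r_p\colon K_{2n-1}(L)\to H^1(L,\Q_p(n)),
\]
the question is whether the image of $r_p$ spans the target over $\Q_p$.

For $n=2$ the answer is given by Merkurjev's theorem, whose proof is specific to $K_2$. If $L/\Q_p$ is abelian, one has cyclotomic elements, whose regulators are values of $p$-adic polylogarithms (see \cite{BdJ}). For odd $n$ a positive answer would follow from Schneider's conjecture \cite{Schneider} for totally real fields, but that conjecture is open even for $\Q$.

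In this paper we answer the question for all $L$ and all $n$. Write $w_n$ for the order of the finite cyclic group $H^0(L,\Q/\Z(n))$, and $\Q^{(\fc)}$ for the $\Q$-vector space whose dimension is the cardinality of the continuum. We prove (see Theorem \ref{thm:main}):

\begin{thm*}
Let $L/\Q_p$ be an extension of finite degree $d$. Then
\begin{align*}
K_{2n}(L)&\cong \Z/w_n\oplus\Q^{(\fc)} && (n\geq1),\\
K_{2n-1}(L)&\cong \Z/w_n\oplus R_n\oplus\Q^{(\fc)} && (n\geq2),
\end{align*}
where $R_n$ is a countable, dense and pure subgroup of $\Z_p^d$, isomorphic to the image of $r_p$. In particular, the torsion subgroup of $K_i(L)$ is finite for every $i$.
\end{thm*}

So the group $\Q_p/\Z_p$ never occurs. We do not determine the rank of $R_n$. It is at least $d$, and finding it is a problem on the $\Q$-linear independence of $p$-adic periods.

The theorem has the following global consequence (see \ref{cor:capitulation}), a principal ideal theorem for even K-groups with a prescribed local condition.

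\begin{cor*}
Let $F$ be a number field, $v$ a finite place of $F$, and $n\geq1$. If $a\in K_{2n}(F)$ maps to zero in $K_{2n}(F_v;\Z_\ell)$ for all primes $\ell$, then $a$ vanishes in $K_{2n}(E)$ for some finite extension $E$ of $F$ contained in $F_v$.
\end{cor*}

We also show that the images of Karoubi's relative Chern character and of the $p$-adic Borel regulator span $L$ over $\Q_p$ (Corollary \ref{cor:karoubi}), and that $K_i(\Z_p[G])$ has no subgroup $\Q_p/\Z_p$ for any finite group $G$ (Corollary \ref{cor:orders}).

\smallskip

The main step is to find a number field $E\subset L$ such that already the regulators of $K_{2n-1}(E)$ span $H^1(L,\Q_p(n))$. For a field $E$ given in advance this would be a nonvanishing statement of Leopoldt type. Instead, we start with a totally imaginary field $F$ of large degree having $L$ as a completion, and we construct $E$ as a cyclic extension of $F$. Twisting $\Z_p(1-n)$ by a character of order $p$ does not change the residual representation. It does change the local conditions which the reduction of a $p$-adic cohomology class must satisfy. If the ramified primes are well chosen, no nonzero residual class satisfies all conditions, and global duality gives the result.

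This way of shrinking Selmer groups is due to Mazur and Rubin. The choice of primes follows their treatment of Kolyvagin systems \cite{MR04}, and they used twists by characters of prime order in this manner for abelian varieties \cite{MR10,MR18}. The countability of $R_n$ is proved by a standard rigidity argument, of the kind used by Beilinson \cite{Bei84} for the complex regulator and by Suslin \cite{Sus87} in weight two.

\smallskip

The paper is arranged as follows. Sections \ref{sec:K} and \ref{sec:Galois} state the facts on K-theory and on Galois cohomology that we use. The twisting character is constructed in Section \ref{sec:twist}. In Section \ref{sec:comparison} we determine the image of the regulator (Theorem \ref{thm:span} and Proposition \ref{prop:rigid}) and deduce the main theorem. The corollaries are proved in Subsection \ref{ssec:appl}.

\subsection*{Notation}
For an abelian group $A$ and a prime $\ell$ we write $A[m]$ for the $m$-torsion, $A^\wedge_\ell=\varprojlim A/\ell^\nu$, and $T_\ell A=\varprojlim A[\ell^\nu]$. The group $T_\ell A$ is torsion free, and it vanishes if and only if $A$ has no subgroup $\Q_\ell/\Z_\ell$. A subgroup $B\subset A$ is \emph{pure} if $B\cap mA=mB$ for all $m$.

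The absolute Galois group of a field $F$ is $G_F$, and $\kappa$ is the $p$-adic cyclotomic character. If $F$ is a number field and $S$ a set of places, $G_{F,S}$ is the Galois group of the maximal extension unramified outside $S$. The restriction of a cohomology class $c$ to $G_{F_w}$ is denoted by $c_w$. Cohomology with $p$-adic coefficients is continuous cohomology. The prime $p$ is arbitrary, and $L_0\subset L$ is the subfield of elements algebraic over $\Q$.

\section{Preliminaries on K-theory}\label{sec:K}

\begin{Nr}[Completed K-groups]\label{Nr:completed}
For a ring $A$, the groups $K_i(A;\Z_\ell)$ are the homotopy groups of the $\ell$-completed K-theory spectrum. There is a natural $\Z_\ell$-linear surjection
\begin{equation}\label{eq:tate}
K_i(A;\Z_\ell)\to T_\ell K_{i-1}(A)
\end{equation}
which vanishes on the image of $K_i(A)$. For the field $L$ all groups $K_i(L;\Z/m)$ are finite. Hence so are $K_i(L)[m]$ and $K_i(L)/m$, and there are exact sequences
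\begin{equation}\label{eq:ses}
0\to K_i(L)^\wedge_\ell\to K_i(L;\Z_\ell)\to T_\ell K_{i-1}(L)\to0.
\end{equation}
The middle terms are given by \cite[VI.7]{Weibel}:
\begin{equation}\label{eq:known}
\begin{aligned}
\textstyle\prod_\ell K_{2n}(L;\Z_\ell)&\cong\Z/w_n&&(n\geq1),\\
\textstyle\prod_\ell K_{2n-1}(L;\Z_\ell)&\cong\Z/w_n\oplus\Z_p^d&&(n\geq2).
\end{aligned}
\end{equation}
\end{Nr}

\begin{Nr}[The regulator]\label{Nr:regulator}
Let $n\geq2$. Soul\'e's \'etale Chern classes \cite{Sou79} give homomorphisms
\[
r_p\colon K_{2n-1}(A)\to H^1(\Spec A,\Q_p(n)),
\]
natural in the commutative $\Z[1/p]$-algebra $A$. We use two of their properties.
\begin{enumerate}
\item[(i)] For $A=L$ the map $r_p$ factors through a $\Q_p$-linear isomorphism
\[
K_{2n-1}(L;\Z_p)\otimes\Q\xrightarrow{\cong}H^1(L,\Q_p(n))
\]
(see \cite[VI.7]{Weibel}).
\item[(ii)] Let $E$ be a number field and $S$ a finite set of places containing those above $p$ and $\infty$. Then $r_p$ induces an isomorphism
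\[
K_{2n-1}(E)\otimes\Q_p=K_{2n-1}(\cO_{E,S})\otimes\Q_p\xrightarrow{\cong}H^1(G_{E,S},\Q_p(n))
\]
(see \cite{Sou79,Sou81,DF} and \cite[VI.8--9]{Weibel}).
\end{enumerate}
\end{Nr}

The following elementary lemma recovers a group from its completions.

\begin{lemma}\label{lem:groups}
Let $A$ be an abelian group such that $A[\ell]$ and $A/\ell$ are finite and $T_\ell A=0$ for every prime $\ell$. Assume that $\prod_\ell A^\wedge_\ell\cong\Phi\oplus N$ with $\Phi$ finite and $N$ torsion free. Then $A\cong\Phi\oplus R\oplus D$, where $D$ is a $\Q$-vector space and $R$ is the image of $A$ in $N$. This image is dense and pure.
\end{lemma}

\begin{proof}
Since $A[\ell]$ is finite, the $\ell$-primary torsion subgroup $A\{\ell\}$ is the sum of a finite group and copies of $\Q_\ell/\Z_\ell$. As $T_\ell A=0$, it is finite. A finite pure subgroup is a direct summand, so $A=A\{\ell\}\oplus A'$ with $A'[\ell]=0$. The $\ell$-completion of $A'$ is torsion free. Hence $A\{\ell\}$ is isomorphic to the torsion subgroup of $A^\wedge_\ell$.

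It follows that the torsion subgroup of $A$ is isomorphic to $\Phi$. It is therefore a direct summand, say $A\cong\Phi\oplus B$, and $N\cong\varprojlim_m B/m$. The kernel of $B\to N$ is $D=\bigcap_m mB$. Since $B$ is torsion free, $D$ is uniquely divisible, and so $B\cong R\oplus D$. The last assertion holds because $R/m=B/m\cong N/m$ for all $m$.
\end{proof}

\section{Preliminaries on Galois cohomology}\label{sec:Galois}

Let $F$ be a totally imaginary number field. Let $k$ be a finite extension of $\mathbf F_p$ or of $\Q_p$, and let $M$ be a continuous representation of $G_{F,S}$ on a finite dimensional $k$-vector space. Here $S$ is a finite set of places containing those above $p$ and $\infty$. Put $M^*=\Hom_k(M,k)(1)$, and write $h^i$ for $\dim_kH^i$. References for this section are \cite[Ch.~VII, VIII]{NSW} and \cite[Ch.~1]{Rubin}.

\begin{Nr}[Local duality]\label{Nr:local}
Let $w$ be a finite place. The cup product gives a perfect pairing $\langle\,,\rangle_w$ between $H^i(F_w,M)$ and $H^{2-i}(F_w,M^*)$, and
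\begin{equation}\label{eq:euler}
h^1(F_w,M)-h^0(F_w,M)-h^2(F_w,M)=
\begin{cases}
[F_w:\Q_p]\dim M& w\mid p,\\
0& w\nmid p.
\end{cases}
\end{equation}
If $w\nmid p$ and $M$ is unramified at $w$, the subspaces of unramified classes $H^1_\ur(F_w,M)$ and $H^1_\ur(F_w,M^*)$ are exact annihilators of each other. At the archimedean places $H^1$ vanishes.
\end{Nr}

\begin{Nr}[Global duality]\label{Nr:PT}
By the theorem of Poitou and Tate, the image of $H^1(G_{F,S},M)$ in $\bigoplus_{w\in S}H^1(F_w,M)$ is the exact annihilator of the image of $H^1(G_{F,S},M^*)$. This has two consequences.
\begin{enumerate}
\item[(i)] If $c\in H^1(G_{F,S},M)$ and $b\in H^1(G_{F,S},M^*)$, then $\sum_{w\in S}\langle c_w,b_w\rangle_w=0$.
\item[(ii)] Let $\Sigma\subset S$. If the map $H^1(G_{F,S},M)\to\bigoplus_{w\in S\smallsetminus\Sigma}H^1(F_w,M)$ is injective, then $H^1(G_{F,S},M^*)\to\bigoplus_{w\in\Sigma}H^1(F_w,M^*)$ is surjective.
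\end{enumerate}
To see (ii), take an element of $\bigoplus_{w\in\Sigma}H^1(F_w,M)$ which annihilates the image of the second map, and extend it by zero to $S$. The result comes from a global class, and this class is zero by assumption.
\end{Nr}

\begin{Nr}[Selmer groups]\label{Nr:Selmer}
Assume that $k$ is finite, and choose a subspace $\cL_w\subset H^1(F_w,M)$ for each $w\in S$. Set
\begin{align*}
\Sel&=\{c\in H^1(G_{F,S},M)\mid c_w\in\cL_w\text{ for all }w\in S\},\\
\Sel^*&=\{b\in H^1(G_{F,S},M^*)\mid b_w\in\cL_w^\perp\text{ for all }w\in S\}.
\end{align*}
These groups are finite. The formula of Greenberg and Wiles \cite[(8.7.9)]{NSW} states that
\begin{equation}\label{eq:GW}
\begin{split}
\dim\Sel-\dim\Sel^*={}&h^0(F,M)-h^0(F,M^*)\\
&+\sum_{w\in S}\bigl(\dim\cL_w-h^0(F_w,M)\bigr).
\end{split}
\end{equation}
Each archimedean place contributes $-\dim M$ to the sum.
\end{Nr}

\section{The twisting character}\label{sec:twist}

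In this section $F$ is a totally imaginary number field and $v$ is a place above $p$ such that
\begin{equation}\label{eq:degree}
[F_v:\Q_p]+1\leq\tfrac12[F:\Q].
\end{equation}
Our aim is to prove the following statement.

\begin{prop}\label{prop:twist}
Let $m\in\Z$. There exist a finite set of places $S'$ containing those above $p$ and $\infty$, a finite extension $C/\Q_p$, and a character $\psi\colon G_{F,S'}\to C^\times$ of finite order, with the following properties.
\begin{enumerate}
\item[(i)] The character $\psi$ is trivial on $G_{F_v}$.
\item[(ii)] For $V=C(\psi\kappa^m)$, the map
\[
H^1(G_{F,S'},V)\to\bigoplus_{w\in S',\,w\neq v}H^1(F_w,V)
\]
is injective.
\end{enumerate}
\end{prop}

We construct $\psi$ as a product $\varepsilon\chi$, where $\varepsilon$ has order prime to $p$ and $\chi^p=1$. The factor $\chi$ kills the cohomology. The purpose of $\varepsilon$ is to provide primes at which $\chi$ may ramify without any effect.

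\begin{lemma}\label{lem:epsilon}
There is a character $\varepsilon\colon G_F\to\ol\Q_p^\times$ of finite order prime to $p$ which is trivial on $G_{F_v}$ and nontrivial on $G_{F(\mu_p)}$.
\end{lemma}

\begin{proof}
Choose a prime $r\neq p$ and two distinct primes $\ell_1,\ell_2\equiv1\bmod r$ which are unramified in $F(\mu_p)$. The Dirichlet characters modulo $\ell_1\ell_2$ of order dividing $r$ form a group of order $r^2$. So there is a nontrivial one, $\varepsilon$, with $\varepsilon(p)=1$. As a character of $G_\Q$ it is trivial on $G_{\Q_p}$. It is ramified at $\ell_1$ or at $\ell_2$, and hence nontrivial on $G_{F(\mu_p)}$.
\end{proof}

\begin{Nr}\label{Nr:setup}
Fix such an $\varepsilon$. Let $S$ consist of the places above $p$ and $\infty$ and the places where $\varepsilon$ ramifies. Let $F_1$ be the compositum of $F(\mu_p)$ and the field cut out by $\varepsilon$. It is abelian over $F$, of degree prime to $p$. We distinguish two kinds of primes of $F$ outside $S$. A prime $\fq$ is \emph{split} if it splits completely in $F_1$. A prime $\fl$ is \emph{auxiliary} if it splits completely in $F(\mu_p)$ and $\varepsilon(\Frob_\fl)\neq1$.

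Let $C$ be generated over $\Q_p$ by the values of $\varepsilon$ and a primitive $p$-th root of unity $\zeta$. Let $\cO$ be its ring of integers and $k$ its residue field. Since $\varepsilon$ has order prime to $p$, the element $\varpi=\zeta-1$ is a uniformizer of $\cO$. For a character $\chi\colon G_F\to\langle\zeta\rangle$ we put
\[
T_\chi=\cO(\varepsilon\chi\kappa^m).
\]
As $\chi\equiv1\bmod\varpi$, the reduction $M=T_\chi/\varpi T_\chi$ does not depend on $\chi$. It is a one-dimensional representation of $G_{F,S}$ over $k$. The group $G_{F_1}$ acts trivially on $M$ and $M^*$, whereas $G_{F(\mu_p)}$ acts nontrivially on both. In particular,
\begin{equation}\label{eq:h0}
H^0(F,M)=H^0(F,M^*)=0.
\end{equation}
For a place $w$, let $\cL_w(\chi)\subset H^1(F_w,M)$ be the image of the torsion submodule of $H^1(F_w,T_\chi)$. It depends only on the restriction of $\chi$ to $G_{F_w}$.
\end{Nr}

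\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(i)] For every place $w$ we have $\dim\cL_w(\chi)\leq h^0(F_w,M)$.
\item[(ii)] If $\fq$ is split and $\chi$ is ramified at $\fq$, then $\cL_\fq(\chi)\cap H^1_\ur(F_\fq,M)=0$.
\item[(iii)] If $\fl$ is auxiliary, then $H^1(F_\fl,M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W=T_\chi\otimes_\cO C/\cO$, so that $W[\varpi]\cong M$. The torsion submodule of $H^1(F_w,T_\chi)$ is finite, and it is the image of the connecting map
\[
\delta\colon H^0(F_w,W)\to H^1(F_w,T_\chi).
\]

(i) A finite subquotient of $C/\cO$ is a cyclic $\cO$-module, so $\dim\cL_w(\chi)\leq1$. If $H^0(F_w,M)=0$, then $H^0(F_w,W)=0$ and $\cL_w(\chi)=0$.

(ii) Let $\theta=\varepsilon\chi\kappa^m$. On $G_{F_\fq}$ we have $\theta\equiv1\bmod\varpi$, and there is an element $\tau$ of the inertia group with $\theta(\tau)=\zeta$. Hence $H^0(F_\fq,W)=\varpi^{-1}\cO/\cO$. Therefore $\cL_\fq(\chi)\subset\Hom(G_{F_\fq},k)$ is spanned by the reduction of $\delta(\varpi^{-1})$, that is, by
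\[
\sigma\mapsto\frac{\theta(\sigma)-1}{\varpi}\bmod\varpi .
\]
This homomorphism sends $\tau$ to $1$, so it is ramified.

(iii) The group $G_{F_\fl}$ acts nontrivially on $M$ and on $M^*$. By local duality $H^0(F_\fl,M)=H^2(F_\fl,M)=0$, and the claim follows from \eqref{eq:euler}.
\end{proof}

We now form the groups $\Sel$ and $\Sel^*$ of \ref{Nr:Selmer} for the local conditions
\[
\cL_v=H^1(F_v,M),\qquad\cL_w=\cL_w(1)\quad\text{for }w\in S\smallsetminus\{v\},
\]
where $1$ is the trivial character.

\begin{lemma}\label{lem:Q}
There is a finite set $Q$ of split primes such that
\begin{enumerate}
\item[(i)] the map $\Sel\to\bigoplus_{\fq\in Q}H^1_\ur(F_\fq,M)$ is injective, and
\item[(ii)] the map $\Sel^*\to\bigoplus_{\fq\in Q}H^1_\ur(F_\fq,M^*)$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
We first evaluate \eqref{eq:GW}. The global terms vanish by \eqref{eq:h0}. By \eqref{eq:euler} the place $v$ contributes $[F_v:\Q_p]+h^2(F_v,M)\leq[F_v:\Q_p]+1$. Every other finite place contributes at most $0$, by Lemma \ref{lem:local}(i). The archimedean places contribute $-\frac12[F:\Q]$. So \eqref{eq:degree} gives
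\[
s:=\dim\Sel\leq\dim\Sel^*.
\]

Next let $c\in\Sel$ and $b\in\Sel^*$ be nonzero. We claim that there is a split prime $\fq$ with $c_\fq\neq0$ and $b_\fq\neq0$. Since $[F_1:F]$ is prime to $p$, the restrictions of $c$ and $b$ to $G_{F_1}$ are nonzero homomorphisms to $M$ and $M^*$. A group is not the union of two proper subgroups, so there is $\sigma\in G_{F_1}$ with $c(\sigma)\neq0$ and $b(\sigma)\neq0$. Choose a finite Galois extension of $F$ containing $F_1$, through which both homomorphisms factor. By Chebotarev's theorem, the image of $\sigma$ in its Galois group is a Frobenius element at some prime $\fq\notin S$. This prime is split. Since $G_{F_\fq}$ acts trivially on $M$ and $M^*$, the classes $c_\fq$ and $b_\fq$ are homomorphisms, and they do not vanish on Frobenius. This proves the claim.

We choose $\fq_1,\dots,\fq_s$ inductively. Let $\Sel_j\subset\Sel$ and $\Sel^*_j\subset\Sel^*$ consist of the classes vanishing at $\fq_1,\dots,\fq_j$. Assume that $j<s$ and that both subspaces have codimension $j$. Then both are nonzero, and the claim gives a split prime $\fq_{j+1}$ at which neither of them restricts to zero. At a split prime, $H^1_\ur$ is one-dimensional for $M$ and for $M^*$. Hence $\Sel_{j+1}$ and $\Sel^*_{j+1}$ have codimension $j+1$. At the end $\Sel_s=0$ and $\Sel_s^*$ has codimension $s$. So $Q=\{\fq_1,\dots,\fq_s\}$ has both properties.
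\end{proof}

\begin{lemma}\label{lem:chi}
Let $Q$ be a finite set of split primes. There exist a finite set $P$ of auxiliary primes and a character $\chi\colon G_{F,S\cup Q\cup P}\to\langle\zeta\rangle$ which is trivial on $G_{F_w}$ for all $w\in S$ and ramified at all $\fq\in Q$.
\end{lemma}

\begin{proof}
Let $a$ be a nonzero element of the finite group $H^1(G_{F,S\cup Q},\mu_p)$. Its restriction to $G_{F(\mu_p)}$ is a nontrivial homomorphism, and so is the restriction of $\varepsilon$. Choose $\sigma\in G_{F(\mu_p)}$ outside both kernels. As in the previous proof, Chebotarev's theorem gives an auxiliary prime $\fl$ with $a_\fl\neq0$. Let $P$ contain one such prime for each $a$, and put $S'=S\cup Q\cup P$.

A class in $H^1(G_{F,S'},\mu_p)$ which vanishes at all $\fl\in P$ is unramified there, so it comes from $H^1(G_{F,S\cup Q},\mu_p)$. By the choice of $P$ it is zero. Hence, by \ref{Nr:PT}(ii), the map
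\[
\Hom(G_{F,S'},\Z/p)\to\bigoplus_{w\in S\cup Q}\Hom(G_{F_w},\Z/p)
\]
is surjective. It remains to note that for $\fq\in Q$ the field $F_\fq$ contains $\mu_p$, and therefore has a ramified cyclic extension of degree $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:twist}]
Choose $Q$ as in Lemma \ref{lem:Q}, and then $P$ and $\chi$ as in Lemma \ref{lem:chi}. Put $S'=S\cup Q\cup P$ and $\psi=\varepsilon\chi$. Then (i) holds, and $V=T_\chi\otimes_\cO C$.

The $\cO$-module $H=H^1(G_{F,S'},T_\chi)$ is finitely generated, and $H\otimes_\cO C=H^1(G_{F,S'},V)$. Let $N\subset H$ consist of the classes $y$ such that $y_w$ is torsion for all $w\in S'\smallsetminus\{v\}$. The kernel in (ii) is $N\otimes_\cO C$. We show that $N=0$.

Let $y\in N$, and let $c\in H^1(G_{F,S'},M)$ be its reduction. Then $c_w\in\cL_w(\chi)$ for all $w\in S'\smallsetminus\{v\}$. Since $\chi$ is locally trivial on $S$ and no condition is imposed at $v$, we have $c_w\in\cL_w$ for all $w\in S$. By Lemma \ref{lem:local}(iii) we have $c_\fl=0$ for $\fl\in P$. Hence \ref{Nr:PT}(i) reduces to
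\[
\sum_{\fq\in Q}\langle c_\fq,b_\fq\rangle_\fq=0\qquad\text{for all }b\in\Sel^*.
\]
By Lemma \ref{lem:Q}(ii), each $c_\fq$ annihilates $H^1_\ur(F_\fq,M^*)$ and is therefore unramified. Lemma \ref{lem:local}(ii) now gives $c_\fq=0$ for all $\fq\in Q$. Thus $c$ is unramified outside $S$ and belongs to $\Sel$. By Lemma \ref{lem:Q}(i), $c=0$.

We have shown that $N\subset\varpi H$. By its definition $N$ is saturated in $H$, so $N=\varpi N$. By Nakayama's lemma, $N=0$.
\end{proof}

\section{Comparison with the completed K-groups}\label{sec:comparison}

We return to the field $L$ of degree $d$ over $\Q_p$.

\subsection{The span of the regulator}

\begin{thm}\label{thm:span}
For every $n\geq2$ there is a number field $E\subset L$ such that the image of
\[
K_{2n-1}(E)\to K_{2n-1}(L)\xrightarrow{r_p}H^1(L,\Q_p(n))
\]
spans the target over $\Q_p$.
\end{thm}

\begin{proof}
By Krasner's lemma, $L$ contains a dense number field. Infinitely many imaginary quadratic fields embed into $\Q_p$. Adjoining enough of them, we obtain a totally imaginary number field $F$, dense in $L$, with $[F:\Q]\geq2d+2$. The inclusion $F\subset L$ defines a place $v$ with $F_v=L$, and \eqref{eq:degree} holds. We take $\ol F$ inside $\ol L$, so that $G_L\subset G_F$.

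Apply Proposition \ref{prop:twist} with $m=1-n$. Then $V^*=C(\psi^{-1}\kappa^n)$, and by \ref{Nr:PT}(ii) the restriction map
\begin{equation}\label{eq:onto}
H^1(G_{F,S'},V^*)\to H^1(L,V^*)=H^1(L,\Q_p(n))\otimes_{\Q_p}C
\end{equation}
is surjective. Let $E\subset\ol F$ be the fixed field of $\ker\psi$. Since $\psi$ is trivial on $G_L$, we have $E\subset L$. Writing $S'$ also for the set of places of $E$ above $S'$, the map \eqref{eq:onto} factors through
\[
H^1(G_{E,S'},V^*)=H^1(G_{E,S'},\Q_p(n))\otimes_{\Q_p}C.
\]
Hence $H^1(G_{E,S'},\Q_p(n))\to H^1(L,\Q_p(n))$ is surjective. The theorem follows from \ref{Nr:regulator}(ii) and the naturality of $r_p$.
\end{proof}

\subsection{Rigidity}

\begin{Nr}\label{Nr:specialize}
The field $L$ is the filtered union of its smooth, finitely generated $\Q$-subalgebras $A$, and $K_i(L)=\varinjlim K_i(A)$. Given such an $A$, let $E_A$ be the algebraic closure of $\Q$ in its field of fractions. It is a number field, and it is contained in $A$ because $A$ is normal. The scheme $U=\Spec A$ is smooth and geometrically connected over $E_A$, and the inclusion $A\subset L$ is a point $x\in U(L)$.

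There is also a point $x_0\in U(L_0)$, that is, a homomorphism of $E_A$-algebras $A\to L_0$. Indeed, choose an \'etale map from a Zariski neighbourhood of $x$ to an affine space over $E_A$. It is open on $L$-points. So its image contains a point with coordinates in the dense subfield $L_0$, and any $L$-point above that point is defined over $L_0$.
\end{Nr}

\begin{prop}\label{prop:rigid}
For $n\geq2$, the groups $K_{2n-1}(L)$ and $K_{2n-1}(L_0)$ have the same image in $H^1(L,\Q_p(n))$. In particular, the image of $r_p$ is countable.
\end{prop}

\begin{proof}
Write a given element of $K_{2n-1}(L)$ as $x^*\xi$ with $\xi\in K_{2n-1}(A)$, in the notation of \ref{Nr:specialize}. Put $E=E_A$. The Hochschild--Serre spectral sequence \cite{Jannsen} gives an exact sequence
\[
0\to H^1(E,\Q_p(n))\to H^1(U,\Q_p(n))\to H^1(U_{\ol E},\Q_p(n))^{G_E}.
\]
Since $U$ is smooth, the Frobenius weights of $H^1(U_{\ol E},\Q_p(n))$ at almost all primes lie in $\{1-2n,\,2-2n\}$. They are negative, so the last term vanishes. Hence $r_p(\xi)$ comes from $H^1(E,\Q_p(n))$, and its pullback to $L$ is the same along all points of $U(L)$. In particular, $r_p(x^*\xi)=r_p(x_0^*\xi)$ in $H^1(L,\Q_p(n))$. Finally, $K_{2n-1}(L_0)$ is countable because $L_0$ is.
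\end{proof}

\subsection{The comparison}

\begin{thm}\label{thm:main}
For every $i\geq2$ and every prime $\ell$, the map $K_i(L)^\wedge_\ell\to K_i(L;\Z_\ell)$ is an isomorphism. Moreover,
\begin{align*}
K_{2n}(L)&\cong \Z/w_n\oplus\Q^{(\fc)} && (n\geq1),\\
K_{2n-1}(L)&\cong \Z/w_n\oplus R_n\oplus\Q^{(\fc)} && (n\geq2),
\end{align*}
where $R_n\cong r_p(K_{2n-1}(L))$ is a countable, dense and pure subgroup of $\Z_p^d$.
\end{thm}

\begin{proof}
We first show that $T_\ell K_{i-1}(L)=0$ for all $i\geq2$ and all $\ell$. This group is torsion free. By \eqref{eq:tate} it is a quotient of the cokernel of
\[
K_i(L)\otimes\Z_\ell\to K_i(L;\Z_\ell),
\]
so it suffices to see that this cokernel is finite. If $i$ is even or $\ell\neq p$, the target is itself finite by \eqref{eq:known}. If $i=2n-1$ and $\ell=p$, the target is a finitely generated $\Z_p$-module, and the map is rationally surjective by Theorem \ref{thm:span} and \ref{Nr:regulator}(i).

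The first assertion now follows from \eqref{eq:ses}. Together with \eqref{eq:known}, it shows that Lemma \ref{lem:groups} applies to $K_i(L)$ for $i\geq2$. We obtain
\[
K_{2n}(L)\cong\Z/w_n\oplus D_{2n},\qquad K_{2n-1}(L)\cong\Z/w_n\oplus R_n\oplus D_{2n-1}
\]
with $\Q$-vector spaces $D_i$. Here $R_n$ is the image of $K_{2n-1}(L)$ in the torsion free quotient $\Z_p^d$ of $K_{2n-1}(L;\Z_p)$, and it is dense and pure. By \ref{Nr:regulator}(i) it is isomorphic to the image of $r_p$, which is countable by Proposition \ref{prop:rigid}.

It remains to find the dimension of $D_i$. The group $K_i(L)$ has cardinality at most $\fc$. On the other hand, Milnor K-theory $K_i^M(L)\otimes\Q$ injects into $K_i(L)\otimes\Q$ by \cite{Sus84}. Choose an ordered transcendence basis of $L/\Q$; it has cardinality $\fc$. The symbols $\{t_1,\dots,t_i\}$ with $t_1<\dots<t_i$ in this basis are linearly independent, since their images $\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_i}{t_i}$ in $\Omega^i_{L/\Q}$ are. So $K_i(L)\otimes\Q$ has dimension $\fc$. As $R_n$ is countable, $D_i$ has dimension $\fc$ as well.
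\end{proof}

\begin{rem}\label{rem:integers}
Let $\cO_L$ be the ring of integers of $L$. The K-groups of its residue field are finite in positive degrees. By the localization sequence, $K_i(\cO_L)\to K_i(L)$ has finite kernel and cokernel for $i\geq2$. So $K_i(\cO_L)$ also has finite torsion.
\end{rem}

\subsection{Applications}\label{ssec:appl}

There are two regulators with values in $L$ itself: Karoubi's relative Chern character $\ch^\rel\colon K^\rel_{2n-1}(\cO_L)\to L$, in the form given in \cite{Tamme}, and the $p$-adic Borel regulator $b_p\colon K_{2n-1}(\cO_L)\to L$ of Huber and Kings \cite{HK}.

\begin{cor}\label{cor:karoubi}
For $n\geq2$, the images of $\ch^\rel$ and of $b_p$ are countable, and each of them spans $L$ over $\Q_p$.
\end{cor}

\begin{proof}
The Bloch--Kato exponential $\exp\colon L\to H^1(L,\Q_p(n))$ is an isomorphism for $n\geq2$ \cite[Example 3.9]{BK}. By \cite[Theorem 1.3.2]{HK}, $\exp\circ\,b_p$ is a nonzero rational multiple of $r_p$. By \cite[\S5.3]{Tamme}, the map $K^\rel_{2n-1}(\cO_L)\to K_{2n-1}(\cO_L)$ is a rational isomorphism, and its composite with $r_p$ is $\exp\circ\ch^\rel$. Now apply Theorem \ref{thm:span}, Proposition \ref{prop:rigid} and Remark \ref{rem:integers}.
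\end{proof}

\begin{cor}\label{cor:capitulation}
Let $F$ be a number field, $v$ a finite place of $F$, and $n\geq1$. If $a\in K_{2n}(F)$ maps to zero in $K_{2n}(F_v;\Z_\ell)$ for all primes $\ell$, then $a$ vanishes in $K_{2n}(E)$ for some finite extension $E$ of $F$ contained in $F_v$.
\end{cor}

\begin{proof}
Put $L=F_v$. By Borel's theorem, $K_{2n}(F)$ is a torsion group \cite[IV.1.18]{Weibel}. By Theorem \ref{thm:main}, the kernel of $K_{2n}(L)\to\prod_\ell K_{2n}(L;\Z_\ell)$ is torsion free. So $a$ vanishes in $K_{2n}(L)$, and hence in $K_{2n}(A)$ for some algebra $A$ as in \ref{Nr:specialize} which contains $F$. Applying the $F$-algebra homomorphism $x_0\colon A\to L_0$, we see that $a$ vanishes in $K_{2n}(L_0)$. The field $L_0$ is the filtered union of the finite extensions of $F$ inside $L$, and the claim follows.
\end{proof}

\begin{cor}\label{cor:orders}
Let $\Lambda$ be a $\Z_p$-order in a finite dimensional semisimple $\Q_p$-algebra, for example $\Lambda=\Z_p[G]$ with $G$ finite. Then $K_i(\Lambda)$ has no subgroup $\Q_p/\Z_p$ for any $i\geq1$.
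\end{cor}

\begin{proof}
By \eqref{eq:tate} it suffices to show that
\begin{equation}\label{eq:order}
K_j(\Lambda)\otimes\Q_p\to K_j(\Lambda;\Z_p)\otimes\Q
\end{equation}
is surjective for $j\geq2$. Put $B=\Lambda[1/p]$. Let $Z$ be the centre of $B$, let $\cO_Z$ be the maximal order of $Z$, and let $\Lambda'\supset\Lambda$ be a maximal order of $B$. For $\cO_Z$ in place of $\Lambda$, the map \eqref{eq:order} is surjective by Theorem \ref{thm:main} and Remark \ref{rem:integers}. So it is enough to prove that the inclusions $\cO_Z\subset\Lambda'\supset\Lambda$ induce isomorphisms on both sides of \eqref{eq:order}.

Consider the left side. For large $\nu$, the ideal $I=p^\nu\Lambda'$ lies in $\Lambda$. Since $I\otimes\Q$ is unital, $I$ satisfies excision in rational K-theory \cite{SW}. The K-groups of the finite rings $\Lambda/I$ and $\Lambda'/I$ are finite in positive degrees. Hence $K_j(\Lambda)\otimes\Q\cong K_j(\Lambda')\otimes\Q$. By localization, $K_j(\Lambda')\otimes\Q\cong K_j(B)\otimes\Q$ and $K_j(\cO_Z)\otimes\Q\cong K_j(Z)\otimes\Q$. Finally, $K_j(Z)\otimes\Q\to K_j(B)\otimes\Q$ is an isomorphism by \cite{GHR}.

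Consider the right side. The $p$-completed K-theory of a finite $\Z_p$-algebra agrees with its continuous K-theory \cite[Theorem C]{HM97}. Beilinson's comparison of continuous K-theory with cyclic homology \cite{Bei14} therefore gives isomorphisms
\[
K_j(\Lambda;\Z_p)\otimes\Q\cong HC_{j-1}(\Lambda[1/p]/\Q_p)\qquad(j\geq2),
\]
natural in the order $\Lambda$. The inclusion $Z\subset B$ induces an isomorphism on cyclic homology over $\Q_p$, as one checks after extending scalars to $\ol\Q_p$. This completes the proof.
\end{proof}

\end{document}
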